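# Two-weight inequalities for the Bergman projection and the Hilbert transform, for all exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, by testing on Carleson boxes, the pairs of weights for which the Bergman projection of the disc is bounded from one weighted $L^2$ space to another. No regularity of the weights is assumed. With quadratic testing, the characterization holds from $L^p$ to $L^q$ for all $1<p,q<\infty$. The same argument applies to the Hilbert transform and proves both two-weight $L^p$ conjectures of Hytönen and Vuorinen, for all $1<p<\infty$ and arbitrary measures.

## 1. Introduction

Let $\sigma,\omega$ be finite positive Borel measures on the unit disc $\mathbb D$, let $s>0$, and put
$$P_\sigma f(z)=\int_{\mathbb D}\frac{f(w)}{(1-z\bar w)^s}\,d\sigma(w).$$
Take $s=2$, $d\sigma=v^{1-p'}dA$ and $d\omega=u\,dA$. Then $P_\sigma:L^p(\sigma)\to L^p(\omega)$ is bounded exactly when the Bergman projection maps $L^p(v)$ boundedly into $L^p(u)$. The choice $s=2+\alpha$ gives the standard weighted projections.

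### Previous results

Békollé and Bonami [4] solved the one-weight problem. Aleman, Pott and Reguera [1] gave a two-weight testing theorem for the positive operator $P^+$ with kernel $|1-z\bar w|^{-2}$. They deduced a characterization for the projection when both weights are squared moduli of analytic functions. Other results assume $B_\infty$ conditions [1, 2], doubling [6], radial symmetry [17] or bump conditions [5]. To my knowledge the problem for arbitrary weights was open even for $p=2$. It does not reduce to the problem for $P^+$ (see Section 9).

For the Hilbert transform, the $L^2$ problem was solved by Lacey, Sawyer, Shen and Uriarte-Tuero [12], Lacey [11] and Hytönen [8], building on Nazarov, Treil and Volberg [16]. There are $L^2$ extensions to Cauchy and Riesz transforms when one measure lies on a curve [13, 15].

For $p\ne2$ the usual testing conditions are insufficient [3]. Following Vuorinen's theorem for dyadic shifts [20], Hytönen and Vuorinen [10] made two conjectures. The first is that the $L^p$ inequality is equivalent to global *quadratic* testing. The second is that it is equivalent to local quadratic testing together with quadratic Muckenhoupt and weak boundedness conditions. The best result I know for non-doubling measures is that of Sawyer and Wick [18]. It requires $4/3<p<4$, no common point masses, and an additional "extended energy" hypothesis.

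### New results

Fix $1<p,q<\infty$. For a finite sequence of functions write
$$\|(\varphi_i)\|_{p,\sigma}=\Big\|\Big(\sum_i|\varphi_i|^2\Big)^{1/2}\Big\|_{L^p(\sigma)}.$$
Consider a family of pairs $(E,h)$, with $E$ a set and $h$ a function. Its *quadratic constant* is the least $C$ such that
$$\|(c_ih_i)\|_{q,\omega}\le C\,\|(c_i1_{E_i})\|_{p,\sigma}\tag{1.1}$$
for all finite sequences $(E_i,h_i)$ in the family and all scalars $c_i$. A star denotes the dual constant, in which $(\sigma,\omega,p,q)$ is replaced by $(\omega,\sigma,q',p')$. If $p\le2\le q$, Minkowski's inequality shows that it suffices to check (1.1) for single pairs.

For a half-open arc $I$ of normalized length $|I|<1$, let $Q_I=\{r\zeta:\zeta\in I,\ 1-|I|<r<1\}$. Let $Q_{\mathbb T}=\mathbb D$. Let $\mathfrak G$, $\mathfrak T$ and $\mathfrak B$ be the quadratic constants of the pairs $(Q_I,h)$ with, respectively,
$$h=P_\sigma1_{Q_I},\qquad h=1_{Q_I}P_\sigma1_{Q_I},\qquad h=|I|^{-s}\sigma(Q_I)1_{Q_I}.$$

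**Theorem A.** *For all $s>0$ and $1<p,q<\infty$, with constants depending only on $s,p,q$,*
$$\|P_\sigma\|_{L^p(\sigma)\to L^q(\omega)}\approx\mathfrak G+\mathfrak G^*\approx\mathfrak B+\mathfrak T+\mathfrak T^*.$$

**Corollary.** *Let $P$ be the Bergman projection and let $\sigma,\omega$ be integrable weights. Then $P(\sigma\,\cdot):L^2(\sigma)\to L^2(\omega)$ is bounded if and only if, for all arcs $I$,*
$$\int_{\mathbb D}|P(\sigma1_{Q_I})|^2\omega\,dA\le C\sigma(Q_I),\qquad\int_{\mathbb D}|P(\omega1_{Q_I})|^2\sigma\,dA\le C\omega(Q_I).$$
*Equivalently, these inequalities hold with the integrals taken over $Q_I$, and $\sigma(Q_I)\omega(Q_I)\le C|I|^4$.*

Now let $\sigma,\omega$ be locally finite positive Borel measures on $\mathbb R$, and put
$$H_\varepsilon f(x)=\int_{|x-u|>\varepsilon}\frac{f(u)}{x-u}\,d\sigma(u).$$
Let $\mathfrak G$ and $\mathfrak T$ be the suprema over $\varepsilon>0$ of the quadratic constants of $(I,H_\varepsilon1_I)$ and $(I,1_IH_\varepsilon1_I)$, where $I$ runs over intervals. Let $\mathfrak A$ be the quadratic constant of the pairs $(I,|I|^{-1}\sigma(I)1_{I'})$, where $|I'|=|I|$ and $\operatorname{dist}(I,I')\in\{|I|,2|I|\}$.

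**Theorem B.** *For all $1<p,q<\infty$, with constants depending only on $p,q$,*
$$\sup_{\varepsilon>0}\|H_\varepsilon\|_{L^p(\sigma)\to L^q(\omega)}\approx\mathfrak G+\mathfrak G^*\approx\mathfrak A+\mathfrak T+\mathfrak T^*.$$

The constant $\mathfrak A$ is dominated by the tailed quadratic Muckenhoupt constant of [10]. So the case $p=q$ proves both conjectures. It also shows that the tails and the weak boundedness condition can be dropped.

### Method

A factorization in the style of Maurey and Rubio de Francia [7, Ch. VI] turns the quadratic conditions into $L^2$ conditions for auxiliary measures. The test functions and martingale differences remain those of the original measures, so the known $L^2$ theorems do not apply. We prove the required $L^2$ estimate directly.

We use the good intervals of [16], the energy and global-to-local scheme of [12], and Poisson integrals with holes as in [8]. Two further ingredients are new. Lemma 5.2 is an energy inequality for Bergman kernels with both measures in the interior. Section 6.2 treats the stopping form by a single decomposition according to the size of the Poisson tail, in place of the recursion in [11].

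## 2. A general theorem

We work in the closed upper half-plane. Write $z=x+iy$, $w=u+iv$ and $d(z,w)=|z-\bar w|$. Intervals are closed on the left and open on the right. The centre of $I$ is $x_I$, and $\Lambda I$ is the concentric dilate. Put
$$Q_I=I\times[0,|I|),\qquad T_I=I\times[|I|/2,|I|).$$
We call $Q_I$ a box of length $|I|$, and abbreviate $1_I=1_{Q_I}$ and $\sigma(I)=\sigma(Q_I)$. The measures $\sigma,\omega$ are finite on boxes.

**The kernel.** Fix $s>0$ and $0<\ell_0\le\infty$. Let $k(z,w)$ be $C^2$ on $\{0<d<3\ell_0\}$. Assume that $k$ and its transpose satisfy the following.

**(K1)** $|\nabla_z^jk(z,w)|\lesssim d(z,w)^{-s-j}$ for $j=0,1,2$.

**(K2)** There are $\Lambda\ge4$ and $\theta\in\{0,1\}$, with $\kappa:=s+\theta>1$, such that for each interval $K$ and all $z,z'\in Q_K$ there is a unimodular $\zeta$ with
$$\operatorname{Re}\big[\zeta\,(k(z,w)-\theta k(z',w))\big]\gtrsim\frac{|z-z'|}{|w-x_K|^{s+1}}$$
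whenever $\Lambda\max(|K|/2,v)\le|u-x_K|\le\ell_0$.

**The form.** Let $\mathcal S$ consist of the bounded Borel functions of bounded support that agree with a step function of $x$ on some strip $\{y<\delta\}$. Let $\mathcal S_\delta$ be the subspace of functions constant on each box $Q_{[j\delta,(j+1)\delta)}$.

Let $B(f,g)$ be a bilinear form defined for $f,g\in\mathcal S$ supported in a common box of length at most $\ell_0$. Assume that
$$B(f,g)=\iint k(z,w)f(w)g(z)\,d\sigma(w)\,d\omega(z)$$
whenever $\iint d(z,w)^{-s}|f(w)g(z)|\,d\sigma\,d\omega<\infty$. Assume also that there are $h_I\in L^q(\omega)$ and $h_I^*\in L^{p'}(\sigma)$, supported in $Q_I$, such that
$$B(1_I,g)=\int h_Ig\,d\omega,\qquad B(f,1_I)=\int fh_I^*\,d\sigma$$
for $f,g\in\mathcal S$ supported in $Q_I$.

**The constants.** A *tree* $\mathcal D$ is the set of dyadic subintervals of an interval $I^0$ with $|I^0|\le\ell_0$. For $I,I'\in\mathcal D$ of length $t$, the following are *Whitney pairs* $(E,E')$ of scale $t$:

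- $(Q_I,Q_{I'})$, if $\operatorname{dist}(I,I')\in\{t,2t\}$;
- $(T_I,Q_{I'})$ and $(Q_I,T_{I'})$, if $\operatorname{dist}(I,I')=0$.

We have $d\approx t$ on $E\times E'$. These products cover $(Q_{I^0}\times Q_{I^0})\cap\{d>0\}$. Indeed, descend the tree until the two points no longer lie in equal or adjacent boxes.

Let $\mathfrak A$ and $\mathfrak T$ be the suprema over trees of the quadratic constants of $(E,t^{-s}\sigma(E)1_{E'})$ and $(Q_I,h_I)$. Define $\mathfrak T^*$ dually, using $h_I^*$.

**Theorem C.** *If $f,g\in\mathcal S_\delta$ are supported in a common box of length at most $\ell_0/100$, then*
$$|B(f,g)|\lesssim(\mathfrak A+\mathfrak T+\mathfrak T^*)\,\|f\|_{p,\sigma}\|g\|_{q',\omega}.$$
*The constant depends only on $p,q,s$ and the constants in (K1) and (K2).*

Sections 3–6 prove this. After multiplying $\omega$ and $B$ by a constant, we may assume $\mathfrak A+\mathfrak T+\mathfrak T^*\le1$.

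## 3. Changing the measures

Fix a tree $\mathcal D$ and restrict the measures to $Q_{I^0}$. For $\lambda=\sigma$ or $\omega$, let $\varphi_I$ be the $\lambda$-average of $\varphi$ on $Q_I$, taken to be zero on null boxes. With $I_\pm$ the children of $I$, put
$$M\varphi=\sup_I|\varphi|_I1_I,\qquad\Delta_I\varphi=\varphi1_{T_I}+\varphi_{I_-}1_{I_-}+\varphi_{I_+}1_{I_+}-\varphi_I1_I.$$
Let $D_n$ be the sum of the $\Delta_I$ over generation $n$. The $D_n$ are the martingale differences of a filtration. Its $n$th $\sigma$-algebra is generated by the boxes of generation $n$ and the Borel sets disjoint from them.

A family of operators is *$\ell^2$-bounded* if $\|(A_i\varphi_i)\|\lesssim\|(\varphi_i)\|$ for all finite sequences $A_i$ in the family. We use three classical facts on $L^{p_0}$, $1<p_0<\infty$, whose constants do not depend on the measure [9]:

- Doob's maximal inequality.
- Burkholder's square function inequality for $\ell^2$-valued martingales. It implies that the finite sums $\sum\epsilon_I\Delta_I$, with $\epsilon_I\in\{0,\pm1\}$, form an $\ell^2$-bounded family.
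- Stein's inequality, that the conditional expectations of a filtration are $\ell^2$-bounded. It implies the same for the averaging operators on the sets $Q_I$ and $T_I$.

Let $\mathcal R$ consist of the following rank-one operators: the maps $\varphi\mapsto\varphi_Ih_I$, the transposes of the maps $\psi\mapsto\psi_Ih_I^*$, and the maps $\varphi\mapsto t^{-s}1_{E'}\int_E\varphi\,d\sigma$ for Whitney pairs. By Stein's inequality and our normalization, $\mathcal R$ is $\ell^2$-bounded from $L^p(\sigma)$ to $L^q(\omega)$.

Write $\|\cdot\|_\nu$ for the norm of $L^2(\nu)$. Unless stated otherwise, averages, $\Delta_I$ and $M$ always refer to the original measures.

**Lemma 3.1.** *Let $\|f\|_{p,\sigma}\le1$ and $\|g\|_{q',\omega}\le1$. There are positive functions $a,b$ such that the measures*
$$\sigma_\pm=a^{\pm1}\sigma,\qquad\omega_\pm=b^{\pm1}\omega$$
*are finite, $\|f\|_{\sigma_+}+\|g\|_{\omega_-}\lesssim1$, and the following hold.*

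**(W1)** *In each of the spaces $L^2(\sigma_\pm)$ and $L^2(\omega_\pm)$ we have $\|M\varphi\|\lesssim\|\varphi\|$. Also, for every finite $\mathcal I\subset\mathcal D$,*
$$\sum_{I\in\mathcal I}\|\Delta_I\varphi\|^2\approx\Big\|\sum_{I\in\mathcal I}\Delta_I\varphi\Big\|^2\lesssim\|\varphi\|^2.$$

**(W2)** *For some $\eta=\eta(p,q)\in(0,1)$ and all $E\subset Q_I$, we have $\sigma_\pm(E)\lesssim(\sigma(E)/\sigma(I))^\eta\sigma_\pm(I)$. The same holds for $\omega$.*

**(W3)** *$\|h_I\|_{\omega_+}^2\lesssim\sigma_+(I)$ and $\|h_I^*\|_{\sigma_-}^2\lesssim\omega_-(I)$.*

**(W4)** *$\sigma_-(E)\,\omega_+(E')\lesssim t^{2s}$ for each Whitney pair of scale $t$.*

*Proof.* Suppose a family of operators $A$ has $\ell^2$-bound $C$ from $L^p$ to $L^q$. We need two factorization facts.

(a) If $p,q\ge2$ and $0\le V\in L^{(q/2)'}$, there is $\widetilde V\ge0$ with $\|\widetilde V\|_{(p/2)'}\le C^2\|V\|_{(q/2)'}$ and
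$$\int|A\varphi|^2V\le\int|\varphi|^2\widetilde V\quad\text{for all }A,\varphi.$$

(b) If $q\le2\le p$, there are $U,V\ge0$ in the unit balls of $L^{(p/2)'}$ and $L^{(q'/2)'}$ with
$$2\Big|\int(A\varphi)\psi\Big|\le C\Big(\int|\varphi|^2U+\int|\psi|^2V\Big)\quad\text{for all }A,\varphi,\psi.$$

To prove either one, sum the desired inequality over a finite list of operators and functions. By $\ell^2$-boundedness and duality, the summed inequality holds for some admissible weight, or pair of weights. The admissible weights form a weak-* compact convex set. The summed inequalities form a convex cone of continuous affine constraints on that set. The minimax theorem gives one choice satisfying them all.

Next let $p_0\ge2$ and $U\ge0$, with $\|U\|_{L^{(p_0/2)'}(\lambda)}\lesssim1$. We construct a *regular majorant* $W\ge U$. This means that $W$ is bounded below, $\|W\|_{(p_0/2)'}\lesssim1$, and $W^{\pm1}\lambda$ satisfy (W1) and (W2).

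For $p_0=2$ take a constant. Otherwise fix $1<\tau<(p_0/2)'$, and let $U_0$ be $U$ plus a small positive constant. Define
$$U_{n+1}=\widetilde U_n+(MU_n^\tau)^{1/\tau},$$
where (a) is applied to the operators $\sum\epsilon_I\Delta_I$ on $L^{p_0}(\lambda)$. Then $\|U_{n+1}\|\le C_1\|U_n\|$. Put $W=\sum_n(2C_1)^{-n}U_n$.

The operators $\sum\epsilon_I\Delta_I$ are uniformly bounded on $L^2(W\lambda)$, and by duality on $L^2(W^{-1}\lambda)$. Averaging over signs gives the martingale part of (W1). Moreover,
$$((W^\tau)_I)^{1/\tau}\lesssim\operatorname*{ess\,inf}_{Q_I}W.$$
This gives (W2) for $W$ by Hölder's inequality. It gives (W2) for $W^{-1}$ because $W^{-1}\lesssim1/W_I\le(W^{-1})_I$ on $Q_I$. It also gives $W_I(W^{-1})_I\lesssim1$. As in [14], it follows that
$$M\varphi\lesssim M^{W\lambda}\big(W^{-1}M^{\lambda/W}(W\varphi)\big),$$
where the superscript indicates the measure used for averaging. The same holds with $W^{-1}$ in place of $W$. Doob's inequality completes (W1).

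Now choose $a$ and $b$ as follows.

- If $p,q\ge2$, let $b$ be a regular majorant of $|g|^{2-q'}$, with $p_0=q$. Apply (a) to $\mathcal R$, and let $a$ be a regular majorant of $\widetilde b$, with $p_0=p$.
- If $p,q\le2$, apply the preceding case to the transposed family.
- If $q<2<p$, let $a$ and $1/b$ be regular majorants of the weights in (b).
- If $p<2<q$, let $1/a$ and $b$ be regular majorants of $|f|^{2-p}$ and $|g|^{2-q'}$, with $p_0=p'$ and $p_0=q$. Hölder's inequality gives $\|\varphi\|_{p,\sigma}\lesssim\|\varphi\|_{\sigma_+}$ and $\|\psi\|_{\omega_+}\lesssim\|\psi\|_{q,\omega}$.

In every case the bounds on $f$ and $g$ follow from majorization or Hölder's inequality. In every case $\mathcal R$ is uniformly bounded from $L^2(\sigma_+)$ to $L^2(\omega_+)$, and this yields (W3) and (W4). ∎

Conditions (W1)–(W4) are symmetric under $(\sigma,\sigma_+,\sigma_-)\leftrightarrow(\omega,\omega_-,\omega_+)$.

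**Lemma 3.2.** *Let $\|\cdot\|$ and $\|\cdot\|_*$ be the norms of $L^p(\sigma)$ and $L^{q'}(\omega)$, or those of $L^2(\sigma_+)$ and $L^2(\omega_-)$. Then*
$$\iint_{t\le d\le2t}|\varphi(w)\psi(z)|\,d\sigma\,d\omega\lesssim t^s\|\varphi\|\,\|\psi\|_*.\tag{3.1}$$
*For adjacent $I,I'\in\mathcal D$ of equal length,*
$$\iint_{Q_I\times Q_{I'}}d^{-s}\,d\sigma\,d\omega\lesssim\|1_I\|\,\|1_{I'}\|_*.\tag{3.2}$$
*For any interval $S$,*
$$(\sigma_-\times\omega_+)\{(w,z):u\in S,\ t\le d\le2t\}\lesssim(1+|S|/t)\,t^{2s}.\tag{3.3}$$
*Finally, suppose $\varphi,\psi\in\mathcal S$ are supported in three consecutive dyadic boxes of length $\ell$ and are constant on the dyadic boxes of length $\ell/2$. Then*
$$|B(\varphi,\psi)|\lesssim\|\varphi\|\,\|\psi\|_*.\tag{3.4}$$

*Proof.* Split the Whitney pairs of scale comparable to $t$ into boundedly many groups, so that within a group the sets $E$ are disjoint and so are the sets $E'$. For each group the operator $\varphi\mapsto\sum t^{-s}1_{E'}\int_E\varphi\,d\sigma$ is bounded, by $\ell^2$-boundedness or by (W4). This proves (3.1). Counting pairs and using (W4) proves (3.3).

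For (3.2), put $\Pi=\sigma(I)\omega(I')$, which we may assume positive, and $Z=\|1_I\|\|1_{I'}\|_*$. For $t\in2^{\mathbb Z}$, the part of $Q_I\times Q_{I'}$ where $t\le d<2t$ lies near the common endpoint. It is therefore covered by boundedly many products $E\times E'\subset Q_I\times Q_{I'}$ on which $d\approx t$. Let $\pi_t\Pi$ be the largest of their $(\sigma\times\omega)$-measures, so that $\pi_t\le1$.

By (3.1), together with (W2) in the weighted case,
$$t^{-s}\pi_t\Pi\lesssim\pi_t^{\eta'}Z$$
for a fixed $\eta'\in(0,1)$. With $\xi_t=t^sZ/\Pi$ this says $\pi_t\lesssim\xi_t^{1/(1-\eta')}$. Hence
$$\sum_tt^{-s}\pi_t\Pi\lesssim Z\sum_t\min\big(\xi_t^{-1},\ \xi_t^{\eta'/(1-\eta')}\big)\lesssim Z.$$

For (3.4), split both functions into their pieces on the boxes of length $\ell/2$ and a piece at height at least $\ell/2$. Use testing for equal boxes, (3.2) for adjacent boxes, and (3.1) for all other pairs. ∎

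For the first pair of norms, (3.1) and (3.2) use only $\mathfrak A$ and do not involve $B$.

## 4. Reduction to a triangular form

Let $r$ be a large integer with $2^{r/2}\ge\Lambda$. Call $I\in\mathcal D$ *good* if
$$\operatorname{dist}(I,\partial I')\ge|I|^{1/2}|I'|^{1/2}$$
for every ancestor $I'$ with $|I'|\ge2^r|I|$. In that case $\Lambda I\subset I'$ for all such ancestors. Call $f\in\mathcal S_\delta$ good if it is the sum of its differences $\Delta_If$ over good intervals of length at least $2\delta$.

**Proposition 4.1.** *Assume (W1)–(W4). For good $f$ and $g$ we have $|B(f,g)|\le C_r\|f\|_{\sigma_+}\|g\|_{\omega_-}$.*

### 4.1. The proposition implies Theorem C

For $\ell=2\delta\cdot4^n\le\ell_0$, let $N(\ell)$ be the $L^p(\sigma)\times L^{q'}(\omega)$ norm of $B$ on pairs in $\mathcal S_\delta$ supported in a common box of length $\ell$ with endpoints in $\delta\mathbb Z$. By (3.4), $N(2\delta)\lesssim1$.

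Cut a box of length $4\ell$ into eight boxes of length $\ell/2$ and the remaining upper part. Equal or adjacent small boxes lie in one box of length $\ell$, and (3.1) handles the other pairs. Thus
$$N(4\ell)\lesssim N(\ell)+1.\tag{4.1}$$
In particular all the $N(\ell)$ are finite.

Let $4\ell\le\ell_0$, and let $f,g$ be an admissible pair for $N(\ell)$, both of norm one. Translate the partition of $\mathbb R$ into intervals of length $4\ell$ by a uniformly random element of $\delta\mathbb Z\cap[0,4\ell)$. Then subdivide dyadically.

Condition on the intervals of one generation. The position of any one of them within its $n$th ancestor is then uniform. So it is bad with conditional probability $\lesssim\sum_{n\ge r}2^{-n/2}$. Let $\varphi_{\rm bad}$ be the sum of $\Delta_I\varphi$ over bad intervals of length at least $2\delta$. Orthogonality gives
$$\mathbb E\|\varphi_{\rm bad}\|_2^2\lesssim2^{-r/2}\|\varphi\|_2^2.$$
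Burkholder's inequality and interpolation give $\mathbb E\|f_{\rm bad}\|_{p,\sigma}+\mathbb E\|g_{\rm bad}\|_{q',\omega}\le\epsilon_r$, where $\epsilon_r\to0$.

With probability at least $3/4$, both supports lie in a single top box $Q_{I^0}$. Choose such a grid for which both bad parts have norm at most $2\epsilon_r$. Write $f=f_{I^0}1_{I^0}+f_{\rm good}+f_{\rm bad}$, and likewise for $g$. All the pieces belong to $\mathcal S_\delta$ and have norm $\lesssim1$.

Testing bounds the terms that contain a top average. Lemma 3.1, applied to the good parts, and Proposition 4.1 bound $B(f_{\rm good},g_{\rm good})$. Therefore
$$N(\ell)\le C_r+C\epsilon_rN(4\ell),$$
with $C$ independent of $r$. Fix $r$ so large that (4.1) lets us absorb the last term. Then $N(\ell)\lesssim1$, and Theorem C follows. From now on constants may depend on $r$.

### 4.2. Removing the error terms

Let $f,g$ be good, and write $\|f\|=\|f\|_{\sigma_+}$ and $\|g\|_*=\|g\|_{\omega_-}$. By symmetry it suffices to sum $B(D_jf,\Delta_Jg)$ over $j$ and over good $J$ of generation $j+n$ with $n\ge0$. (The terms with $n=0$ will be bounded separately, so counting them twice is harmless.)

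Let $\gamma_I$ be $f_I$ minus the average of $f$ on the parent box, with $\gamma_{I^0}=0$. We split $D_jf$ in one of two ways.

- If $\Lambda J$ lies in an interval $I$ of generation $j+1$, write $D_jf=\gamma_I1_I+\varphi_{j,J}$.
- Otherwise $n\le r$. Write $D_jf=1_{3J\times[0,|J|)}D_jf+\varphi_{j,J}$.

In the second case the first summands contribute $\lesssim\|f\|\|g\|_*$ in total, by (3.4), bounded overlap and (W1).

In both cases, for $z\in Q_J$ and $\varphi_{j,J}(w)\ne0$, we have $d(z,w)\ge|J|$. By goodness we also have $d(z,w)\gtrsim2^{n/2}|J|$. Since $\Delta_Jg$ has mean zero, (K1) lets us replace the kernel by $|J|d^{-s-1}$. Summing (3.1) over dyadic $t\gtrsim2^{n/2}|J|$ gives
$$\sum_{J\text{ of generation }j+n}|B(\varphi_{j,J},\Delta_Jg)|\lesssim2^{-n/2}\|D_jf\|\,\|D_{j+n}g\|_*.$$
By (W1), the sum over $j$ and $n$ is $\lesssim\|f\|\|g\|_*$.

It remains to prove
$$\Big|\sum_JB(U_J,\Delta_Jg)\Big|\lesssim\|f\|\,\|g\|_*,\qquad\text{where }U_J=\sum_{I\supset\Lambda J}\gamma_I1_I.\tag{4.2}$$

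## 5. Energy estimates

For $J\in\mathcal D$ with $|J|\ge\delta$, define
$$m_J=\|\Delta_Jz\|_{\omega_+}^2+|J|^{-2}\min_{c\in\overline{Q_J}}\int_{Q_J}|z-c|^4\,d\omega_+.$$
Put $m_J=0$ for smaller $J$, and let $\mu(K)=\sum_{J\subset K}m_J$. For $\Lambda J\subset I\subset F$ put
$$\rho_J(F,I)=\int_{Q_F\setminus Q_I}\frac{d\sigma(w)}{|w-x_J|^{s+1}},\qquad\mathcal E(F,I)=\sum_{J:\,\Lambda J\subset I}m_J\,\rho_J(F,I)^2.$$
In this integral $|w-x_J|\ge2|J|$, so $d(z,w)\approx|w-x_J|$ for $z\in\overline{Q_J}$. In particular,
$$\rho_J(F,I)\approx\rho_K(F,I)\quad\text{if }J\subset K\text{ and }\Lambda K\subset I.\tag{5.1}$$
Let $\mathcal W(I)$ be the family of maximal $K\in\mathcal D$ with $\Lambda K\subset I$. Then
$$\mathcal E(F,I)\approx\sum_{K\in\mathcal W(I)}\mu(K)\rho_K(F,I)^2.\tag{5.2}$$

**Lemma 5.1.** *We have*
$$\mu(K)\lesssim\operatorname{Var}(K):=\min_c\int_{Q_K}|z-c|^2d\omega_+\lesssim|K|^2\omega_+(K).\tag{5.3}$$
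*If $\varphi\in\mathcal S$ vanishes where $|w-x_J|<2|J|$, then*
$$|B(\varphi,\Delta_Jg)|\lesssim m_J^{1/2}\,\|\Delta_Jg\|_*\int\frac{|\varphi(w)|}{|w-x_J|^{s+1}}\,d\sigma(w).\tag{5.4}$$

*Proof.* Fix $c$. By (W1), the first terms of the $m_J$, for $J\subset K$, sum to $\lesssim\|(z-c)1_K\|_{\omega_+}^2$. In the second terms use the point $c_J\in\overline{Q_J}$ nearest to $c$. On $Q_J$ we have $|z-c_J|\le\min(|z-c|,2|J|)$, and
$$\sum_{J:\,z\in Q_J}|J|^{-2}\min(|z-c|,2|J|)^4\lesssim|z-c|^2.$$
This proves (5.3).

For (5.4), let $H(z)=\int k(z,w)\varphi(w)\,d\sigma(w)$. Then $B(\varphi,\Delta_Jg)=\int\Delta_JH\,\Delta_Jg\,d\omega$. Taylor's formula and (W1) give
$$\|\Delta_JH\|_{\omega_+}\lesssim m_J^{1/2}\sup_{Q_J}\big(|\nabla H|+|J||\nabla^2H|\big).$$
Now apply (K1). ∎

**Lemma 5.2.** *If $I_i\subset F$ are disjoint intervals of $\mathcal D$, then $\sum_i\mathcal E(F,I_i)\lesssim\sigma_+(F)$.*

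*Proof.* For $I\subset F$ put
$$Z_I=\big(3\Lambda I\times[|I|/2,|I|)\big)\cap Q_F,\qquad\lambda_I=|I|^{-\kappa}\sigma(Z_I).$$
The sets $Z_I$ have bounded overlap.

Fix $K\in\mathcal W(I_i)$. The kernel representation gives, $\omega$-a.e. on $Q_K$,
$$H(z):=h_F(z)-h_{I_i}(z)=\int_{Q_F\setminus Q_{I_i}}k(z,w)\,d\sigma(w).$$
Suppose $w\in Q_F\setminus Q_{I_i}$ is not in the region covered by (K2). Then $v>|K|/2$ and $|u-x_K|<\Lambda v$. So $w\in Z_I$ for some $I$ with $K\subset I\subset F$. At such a point, for $z,z'\in Q_K$,
$$|k(z,w)-\theta k(z',w)|+\frac{|z-z'|}{|w-x_K|^{s+1}}\lesssim|K|^\theta|I|^{-\kappa}.$$
Using (K2) at all other points, we obtain
$$|z-z'|\,\rho_K(F,I_i)\lesssim|H(z)|+|H(z')|+|K|^\theta\sum_{K\subset I\subset F}\lambda_I.$$

Square this, integrate in $z$ and $z'$ against $\omega_+$, and divide by $\omega_+(K)$. The left side becomes $2\operatorname{Var}(K)\rho_K(F,I_i)^2$. Now sum over the disjoint family $\mathcal K=\bigcup_i\mathcal W(I_i)$. By (W3) the terms containing $H$ contribute $\lesssim\sigma_+(F)$. In view of (5.2) and (5.3), it remains to show
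$$\sum_{K\in\mathcal K}|K|^{2\theta}\omega_+(K)\Big(\sum_{K\subset I\subset F}\lambda_I\Big)^2\lesssim\sigma_+(F).\tag{5.5}$$

Since $\sigma(Z_I)^2\le\sigma_+(Z_I)\sigma_-(Z_I)$, (3.3) gives
$$\lambda_I^2\sum_{K\in\mathcal K,\,K\subset I}|K|^{2\theta}\omega_+(K)\lesssim\sigma_+(Z_I).\tag{5.6}$$
If $\lambda_I>0$, call $\lfloor\log_2\lambda_I\rfloor$ the level of $I$. Let $I^*$ be the largest interval of the same level with $I\subset I^*\subset F$. Put $I$ in the class $\mathcal I_n$ if $|I^*|=2^n|I|$.

Distinct nested intervals of one class have different levels. Thus, along a chain in $\mathcal I_n$, we have $(\sum\lambda_I)^2\lesssim\sum\lambda_I^2$. By (5.6), the left side of (5.5) with $I$ restricted to $\mathcal I_n$ is $\lesssim\sigma_+(E_n)$, where $E_n=\bigcup_{I\in\mathcal I_n}Z_I$.

Each $I^*$ accounts for at most $2^n$ members of $\mathcal I_n$. Each of these satisfies $\sigma(Z_I)\le2\cdot2^{-n\kappa}\sigma(Z_{I^*})$. Hence $\sigma(E_n)\lesssim2^{-n(\kappa-1)}\sigma(F)$, and (W2) gives
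$$\sigma_+(E_n)\lesssim2^{-n\eta(\kappa-1)}\sigma_+(F).$$
Since $\kappa>1$, Minkowski's inequality in $n$ proves (5.5). ∎

**Lemma 5.3.** *Let $p_J(w)=|w-x_J|^{-s-1}1_{\{|w-x_J|\ge2|J|\}}$. For $L\in\mathcal D$,*
$$\Big\|\sum_{J\subset L}m_Jp_J\Big\|_{\sigma_-}^2\lesssim\mu(L).$$

*Proof.* Expand the square as a sum over $J,J'\subset L$. By symmetry we may integrate only where $|w-x_J|\le|w-x_{J'}|$. Choose $t\in2^{\mathbb Z}|I^0|$ with $t\le|w-x_{J'}|<2t$. For $i,j\ge0$, let $\Sigma_{ij}$ be the part in which $|J|=2^{-i}t$ and $|J'|=2^{-j}t$.

First fix $J'$, which fixes $t$. Use $m_J\lesssim|J|^2\omega_+(J)$, and split according to the dyadic size $t'$ of $|w-x_J|$. By (3.3), the sum over $J$ is at most a constant times
$$m_{J'}\,t^{-s-1}(2^{-i}t)^2\sum_{2^{-i}t\le t'\le2t}(t')^{-s-1}\,\frac t{t'}\,(t')^{2s}\lesssim2^{-i\min(s,1)}m_{J'}.$$

Next fix $J$, which again fixes $t$, and use $p_J\le|J|^{-s-1}$. By (3.3), the sum over $J'$ is at most a constant times
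$$m_J\,(2^{-i}t)^{-s-1}(2^{-j}t)^2\,t^{-s-1}\,t^{2s}=2^{i(s+1)-2j}m_J.$$

Therefore $\Sigma_{ij}\lesssim\mu(L)\min(2^{-i\min(s,1)},2^{i(s+1)-2j})$, and this is summable over $i,j\ge0$. ∎

## 6. Proof of the triangular estimate

### 6.1. Stopping intervals

To prove (4.2), split $f=\sum D_jf$ into $r+1$ parts according to $j$ modulo $r+1$. By (W1) it suffices to treat one part, which we again call $f$.

Call $I$ *active* if $\sigma(I)>0$ and the martingale difference of $f$ on the parent of $I$ is nonzero. There are finitely many active intervals, and only they contribute to $U_J$. For active $I$, the average $f_I$ is the sum of $\gamma_{I'}$ over active $I'\supset I$. Parents of active intervals are good, and distinct active generations differ by at least $r+1$. Hence
$$\Lambda I'\subset I\quad\text{whenever }I'\subsetneq I\text{ are active.}\tag{6.1}$$
By (W1),
$$\sum_I|\gamma_I|^2\sigma_+(I)\lesssim\|f\|^2.\tag{6.2}$$

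Let $\alpha_I$ be the $\sigma_+$-average of $Mf$ on $Q_I$, so that $|f_I|\le\alpha_I$. Build a family $\mathcal F$, starting from the maximal active intervals. The children $\operatorname{ch}(F)$ of $F\in\mathcal F$ are the maximal active $I\subsetneq F$ such that
$$\alpha_I>4\alpha_F\quad\text{or}\quad\mathcal E(F,I)>C_0\sigma_+(I).$$
For $C_0$ large, Lemma 5.2 gives $\sum_{I\in\operatorname{ch}(F)}\sigma_+(I)\le\frac12\sigma_+(F)$. The dyadic Carleson embedding theorem and its dual then give
$$\sum_{F\in\mathcal F}\alpha_F^2\sigma_+(F)\lesssim\|Mf\|^2\lesssim\|f\|^2,\qquad\Big\|\sum_{F\in\mathcal F}c_F1_F\Big\|^2\lesssim\sum_{F\in\mathcal F}|c_F|^2\sigma_+(F).\tag{6.3}$$
Let $\mathcal C(F)$ consist of the active intervals whose smallest containing member of $\mathcal F$ is $F$. Then
$$|f_I|\le4\alpha_F\quad\text{and}\quad\mathcal E(F,I)\le C_0\sigma_+(I)\qquad\text{for }I\in\mathcal C(F).\tag{6.4}$$

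We need only consider $J$ for which some active interval contains $\Lambda J$. Let $J^\sharp$ be the smallest such interval, and define $F=F(J)$ by $J^\sharp\in\mathcal C(F)$. List the active intervals from $F$ down to $J^\sharp$ as $F=I_0\supsetneq\dots\supsetneq I_n=J^\sharp$. Then
$$U_J=f_{I_n}1_F+\sum_{i<n}(f_{I_i}-f_{I_n})(1_{I_i}-1_{I_{i+1}})+(1-1_F)U_J.$$
If $F'\in\operatorname{ch}(G)$ contains $\Lambda J$, then $|U_J|\le4\alpha_G$ on $Q_G\setminus Q_{F'}$. So (5.4) gives
$$|B(U_J,\Delta_Jg)|\lesssim\Big(\alpha_F\|\Delta_Jh_F\|_{\omega_+}+m_J^{1/2}(\mathrm{Stop}_J+\mathrm{Far}_J)\Big)\|\Delta_Jg\|_*,$$
where
$$\mathrm{Stop}_J=\sum_{i<n}|f_{I_n}-f_{I_i}|\,\rho_J(I_i,I_{i+1}),\qquad\mathrm{Far}_J=\sum_{G\in\mathcal F}\ \sum_{\substack{F'\in\operatorname{ch}(G)\\F'\supset\Lambda J}}\alpha_G\,\rho_J(G,F').$$

By (W1), (W3) and (6.3),
$$\sum_J\alpha_{F(J)}^2\|\Delta_Jh_{F(J)}\|_{\omega_+}^2\lesssim\sum_F\alpha_F^2\sigma_+(F)\lesssim\|f\|^2.$$
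Since $\sum_J\|\Delta_Jg\|_*^2\lesssim\|g\|_*^2$, it remains to bound $\sum m_J\mathrm{Stop}_J^2$ and $\sum m_J\mathrm{Far}_J^2$ by $C\|f\|^2$.

### 6.2. The stopping term

Fix $F$. Suppose $I\in\mathcal C(F)$ has active chain $F=I_0\supsetneq\dots\supsetneq I_j=I$. If $j\ge2$, put
$$\rho_I^*=\rho_I(I_{j-2},I_{j-1}),\qquad\bar\gamma_I=|\gamma_{I_j}|+|\gamma_{I_{j-1}}|.$$
If $j\le1$, let both be zero. The active children of an active interval are disjoint, so (6.2) holds for $\bar\gamma_I$ too. By (6.1) and (5.1),
$$\rho_J(I_{j-2},I_{j-1})\approx\rho_I^*\quad\text{for all }J\subset I.\tag{6.5}$$

Separate the term $i=n-1$ in $\mathrm{Stop}_J$ and apply (6.5) to the others. With $I=J^\sharp$, this gives
$$\mathrm{Stop}_J\lesssim|\gamma_I|\rho_J(F,I)+Y_I,\qquad Y_I=\sum_{\substack{I'\in\mathcal C(F)\\I'\supset I}}\rho_{I'}^*\big(|f_I-f_{I'}|+\bar\gamma_{I'}\big).$$
The first term contributes at most $\sum_F\sum_{I\in\mathcal C(F)}|\gamma_I|^2\mathcal E(F,I)$. This is $\lesssim\|f\|^2$ by (6.4) and (6.2).

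For the second term put
$$\bar m_I=\sum_{J:\,J^\sharp=I}m_J,\qquad R_I=\sum_{\substack{I'\in\mathcal C(F)\\I'\supset I}}\rho_{I'}^*.$$
If $\Lambda J\subset I$, then $R_I\lesssim\rho_J(F,I)$ by (6.5). So (6.4) gives
$$R_I^2\sum_{I'\subset I}\bar m_{I'}\lesssim\sigma_+(I)\qquad\text{for }I\in\mathcal C(F).\tag{6.6}$$

The numbers $R_I$ increase as $I$ decreases, and $Y_I=0$ if $R_I=0$. For $l\in\mathbb Z$ define the block
$$\mathcal B_l=\{I\in\mathcal C(F):2^l\le R_I<2^{l+1}\}.$$
For $I\in\mathcal B_l$, let $L(I)$ be the maximal member of $\mathcal B_l$ containing $I$. Put
$$\Theta_{F,l}=\sup_{I\in\mathcal B_l}\big(|f_I-f_{L(I)}|+\bar\gamma_I\big)1_I.$$

Let $f^{F,l}$ be the sum of $\Delta_{I'}f$ over those $I'$ whose smallest containing active interval belongs to $\mathcal B_l$. For $I\in\mathcal B_l$, monotonicity of $R$ shows that $f_I-f_{L(I)}=(f^{F,l})_I$. Hence
$$\Theta_{F,l}\le Mf^{F,l}+\Big(\sum_{I\in\mathcal B_l}\bar\gamma_I^21_I\Big)^{1/2}.$$
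Different pairs $(F,l)$ use disjoint sets of martingale differences. By (W1) and (6.2),
$$\sum_{F,l}\|\Theta_{F,l}\|^2\lesssim\|f\|^2.\tag{6.7}$$

Let $I\in\mathcal B_l$, and put $o_j(I)=\inf_{Q_I}\Theta_{F,j}$. Suppose $I'\supset I$ belongs to $\mathcal B_i$. Telescope from $I'$ to $I$ through the successive blocks. The jump on entering a block at its top interval $L$ is at most $\bar\gamma_L$. This gives
$$|f_I-f_{I'}|+\bar\gamma_{I'}\le2\sum_{j=i}^lo_j(I).$$
The numbers $\rho_{I'}^*$ with $I\subset I'\in\mathcal B_i$ sum to at most $2^{i+1}$. Consequently
$$Y_I\lesssim\sum_{j\le l}2^jo_j(I),\qquad\text{and so}\qquad Y_I^2\lesssim\sum_{j\le l}2^{l+j}o_j(I)^2.$$

For $\xi>0$, apply (6.6) to the maximal $I\in\mathcal B_l$ with $o_j(I)>\xi$. Their boxes are disjoint subsets of $\{\Theta_{F,j}>\xi\}$. Integrating in $\xi$ gives
$$\sum_{I\in\mathcal B_l}\bar m_I\,o_j(I)^2\lesssim4^{-l}\|\Theta_{F,j}\|^2.$$
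Therefore, by (6.7),
$$\sum_F\sum_{I\in\mathcal C(F)}\bar m_IY_I^2\lesssim\sum_F\sum_j\sum_{l\ge j}2^{j-l}\|\Theta_{F,j}\|^2\lesssim\|f\|^2.$$

### 6.3. The far term

We use a second stopping family, as in the usual parallel stopping argument for positive operators. Take $\xi_J\ge0$ with $\sum m_J\xi_J^2=1$. Discard intervals with $\mu(K)=0$, and put
$$\beta_K=\mu(K)^{-1}\sum_{J\subset K}m_J\xi_J.$$
Build a family $\mathcal L$ starting from $I^0$. The children of $L\in\mathcal L$ are the maximal $K\subset L$ with $\beta_K>2\beta_L$. Their total $\mu$-mass is at most $\mu(L)/2$. Carleson embedding on the measure space $(\mathcal D,m)$ gives
$$\sum_{L\in\mathcal L}\beta_L^2\mu(L)\lesssim1.\tag{6.8}$$
Let $\pi K$ be the smallest member of $\mathcal L$ containing $K$, so that $\beta_K\le2\beta_{\pi K}$.

For $G\in\mathcal F$, let $\mathcal K(G)=\bigcup_{F\in\operatorname{ch}(G)}\mathcal W(F)$. This is a disjoint family. For $K\in\mathcal W(F)$ write $\rho_K^G=\rho_K(G,F)$. By (5.1),
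$$\sum_Jm_J\xi_J\,\mathrm{Far}_J\lesssim\sum_{G\in\mathcal F}\alpha_G\sum_{K\in\mathcal K(G)}\rho_K^G\,\mu(K)\,\beta_{\pi K}.\tag{6.9}$$

*Terms with $\pi K\subset G$.* Let $\mathcal L(G)$ be the set of intervals $\pi K$ that occur in this way. Lemma 5.2 and (5.2) give $\sum_{K\in\mathcal K(G)}\mu(K)(\rho_K^G)^2\lesssim\sigma_+(G)$. So these terms are bounded by a constant times
$$\sum_G\alpha_G\,\sigma_+(G)^{1/2}\Big(\sum_{L\in\mathcal L(G)}\beta_L^2\mu(L)\Big)^{1/2}.$$

Each $L$ belongs to at most three of the sets $\mathcal L(G)$. To see this, let $K\in\mathcal K(G)$, and suppose $K\subset L\subset G_0\subsetneq G_1\subsetneq G_2\subsetneq G$ with all $G_i\in\mathcal F$. The child $F$ of $G$ containing $K$ contains $G_2$. Then $\Lambda G_1\subset F$ by (6.1), contradicting the maximality of $K$ in $\mathcal W(F)$.

Cauchy–Schwarz, (6.3) and (6.8) now bound these terms by $C\|f\|$.

*Terms with $\pi K\supsetneq G$.* Here $\pi K=\pi G$. For $L\in\mathcal L$ put $\Phi_L=\sum_{G:\,\pi G=L}\alpha_G1_G$. By (5.1),
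$$\sum_{G:\,\pi G=L}\alpha_G\sum_{K\in\mathcal K(G)}\rho_K^G\mu(K)\lesssim\int\Phi_L\sum_{J\subset L}m_Jp_J\,d\sigma.$$
Apply Cauchy–Schwarz with the measures $\sigma_+$ and $\sigma_-$. By (6.3) and Lemma 5.3, the right side is at most a constant times
$$\Big(\sum_{G:\,\pi G=L}\alpha_G^2\sigma_+(G)\Big)^{1/2}\mu(L)^{1/2}.$$
Multiply by $\beta_L$ and sum over $L$. By (6.3) and (6.8), the result is $\lesssim\|f\|$.

Thus (6.9) is $\lesssim\|f\|$, and duality gives $\sum m_J\mathrm{Far}_J^2\lesssim\|f\|^2$. This proves (4.2), Proposition 4.1 and Theorem C. ∎

## 7. Proof of Theorem B

Let $N=\sup_\varepsilon\|H_\varepsilon\|$. By the Marcinkiewicz–Zygmund theorem, a bounded operator from $L^p$ to $L^q$ has an $\ell^2$-valued extension of comparable norm. Hence $\mathfrak G+\mathfrak G^*\lesssim N$. Clearly $\mathfrak T\le\mathfrak G$ and $\mathfrak T^*\le\mathfrak G^*$. For $I,I'$ as in the definition of $\mathfrak A$ and $\varepsilon$ small, $|H_\varepsilon1_I|\ge\sigma(I)/(4|I|)$ on $I'$. Hence $\mathfrak A\le4\mathfrak G$.

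It remains to prove $N\lesssim\mathfrak A+\mathfrak T+\mathfrak T^*$, and we may assume the right side is finite. Regard $\sigma,\omega$ as measures on the boundary of the half-plane. Take $k(z,w)=(z-\bar w)^{-1}$, $s=\theta=1$ and $\ell_0=\infty$. Condition (K1) is clear. In the region of (K2),
$$k(z,w)-k(z',w)=\frac{z'-z}{(u-x_K)^2}\big(1+O(1/\Lambda)\big),$$
so (K2) holds for large $\Lambda$. The transposed kernel is $-\bar k$, so it satisfies both conditions too.

For step functions $f,g$, the numbers $\int(H_\varepsilon f)g\,d\omega$ are bounded in $\varepsilon$. To see this, take a common partition, and use testing for equal intervals and (3.2) near the common endpoints of adjacent ones. Let $B(f,g)$ be the limit along a fixed ultrafilter with $\varepsilon\to0$.

Dominated convergence gives the kernel representation of $B$. The functions $h_I$ and $h_I^*$ are weak limits, and they inherit the quadratic bounds by weak lower semicontinuity of the norm. Theorem C therefore bounds $B$ on dyadic step functions.

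Given $\varepsilon$, choose $t\in2^{\mathbb Z}$ with $t\le\varepsilon<2t$, and let $I_j=[jt,(j+1)t)$. Consider the form
$$B(f,g)-\sum_{|i-j|\le1}B(f1_{I_i},g1_{I_j}).$$
Averaging over random signs, separately for each value of $i-j$, shows that its norm is at most four times that of $B$. It is an absolutely convergent integral form. Its kernel differs from that of $H_\varepsilon$ only where $t\le|x-u|\le2t$, and (3.1) bounds the difference by $C\mathfrak A$. Density completes the proof. ∎

## 8. Proof of Theorem A

Let $N=\|P_\sigma\|$ and $\mathfrak m=\sigma(\mathbb D)^{1/p'}\omega(\mathbb D)^{1/q}$. Write $(1-\xi)^s=\sum_{n\ge0}c_n\xi^n$. Since $s>0$, we have $\sum|c_n|<\infty$.

### Step 1. Necessity

The Marcinkiewicz–Zygmund theorem gives $\mathfrak T+\mathfrak T^*\le\mathfrak G+\mathfrak G^*\lesssim N$.

For $\mathfrak B$ we use a Möbius identity familiar from the theory of Toeplitz products (compare [19]). With $\phi_a(z)=(a-z)/(1-\bar az)$,
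$$\frac{(1-|a|^2)^s}{(1-\bar az)^s(1-a\bar w)^s}=\sum_nc_n\frac{\phi_a(z)^n\,\overline{\phi_a(w)}^{\,n}}{(1-z\bar w)^s}.$$
Let $a$ be $1-|I|$ times the midpoint of $I$. Then $|1-\bar az|\approx1-|a|^2\approx|I|$ on $Q_I$. It follows that
$$|I|^{-s}\sigma(Q_I)1_{Q_I}=\sum_nc_n\,\psi_{I,n}\,P_\sigma\varphi_{I,n},\qquad|\psi_{I,n}|+|\varphi_{I,n}|\lesssim1_{Q_I}.$$
Another application of Marcinkiewicz–Zygmund gives $\mathfrak B\lesssim N$.

### Step 2. The kernel

Use the coordinates $(1-y)e^{2\pi ix}$ near the circle, and lift the measures periodically. Small Carleson boxes become the boxes of Section 2. The kernel is $k=\Psi^{-s}$, where
$$\Psi(z,w)=1-(1-y)(1-v)e^{2\pi i(x-u)}=y+v-2\pi i(x-u)+O(d^2).$$
For small $\ell_0$, condition (K1) holds and $|k|\approx d^{-s}$. The transposed kernel is $\bar k$.

Take $\theta=0$ if $s$ is an even integer, and $\theta=1$ otherwise. Then $\kappa>1$ and $\cos(\pi\kappa/2)\ne0$. In the region of (K2) we have $\Psi=2\pi i(u-x_K)(1+O(\Lambda^{-1}+\ell_0))$. Hence
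$$\Psi^{-\kappa}=(2\pi|u-x_K|)^{-\kappa}\big(e^{\mp i\pi\kappa/2}+O(\Lambda^{-1}+\ell_0)\big).\tag{8.1}$$
The two possible phases have the same nonzero real part. For $\theta=0$ this gives (K2) when $\Lambda$ is large and $\ell_0$ is small, because $|z-z'|\le|w-x_K|$.

For $\theta=1$, let $Z,Z',W$ be the corresponding points of the disc, and put $\Psi_\tau=\tau\Psi(z,w)+(1-\tau)\Psi(z',w)$. Then
$$k(z,w)-k(z',w)=s\,\overline W\,(Z-Z')\int_0^1\Psi_\tau^{-\kappa}\,d\tau.$$
Here $\Psi_\tau$ also satisfies (8.1), $W=e^{2\pi ix_K}+O(\ell_0)$, and $|Z-Z'|\approx|z-z'|$. So (K2) holds again.

### Step 3. Applying Theorem C

With $\mathfrak A$ as in Section 2, we claim that
$$N\lesssim\mathfrak A+\mathfrak T+\mathfrak T^*+\mathfrak m.\tag{8.2}$$
Assume the right side is finite, and put $B(f,g)=\int(P_\sigma f)g\,d\omega$ for $f,g\in\mathcal S$ supported in a small box. We must check that this integral exists and agrees with the iterated integral in the other order.

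For small $\varepsilon$, partition the base into intervals $I_j$ with lengths in $[\varepsilon,2\varepsilon]$, so that $f$ and $g$ are constant on each $Q_{I_j}$. Outside $\bigcup_jQ_{I_j}\times Q_{I_j}$ the double integral converges absolutely, by (3.2). On this union both iterated integrals exist by local testing. Since the boxes are disjoint, each is at most
$$\|f\|_\infty\|g\|_\infty\,(\mathfrak T+\mathfrak T^*)\,\sigma(y<2\varepsilon)^{1/p}\,\omega(y<2\varepsilon)^{1/q'}.$$
This tends to zero with $\varepsilon$, because the measures live on the open disc. So the two orders agree, and $B$ satisfies the hypotheses of Section 2.

Now cut $\mathbb D$ into a central disc and boundedly many small boxes. For bounded, compactly supported $f$ and $g$, Theorem C handles equal or adjacent boxes. On the other pairs of pieces the kernel is bounded, and they contribute $C\mathfrak m$. Approximation gives (8.2).

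Every interval lies in an interval of comparable length from one of three fixed dyadic grids. So both sets of a Whitney pair lie in such a box $Q_L$. By Stein's inequality, the operators $\varphi\mapsto|L|^{-s}1_{Q_L}\int_{Q_L}\varphi\,d\sigma$ have $\ell^2$-bound $\lesssim\mathfrak B$. Hence $\mathfrak A\lesssim\mathfrak B$. Also $\mathfrak m\le\mathfrak B$. This proves
$$N\approx\mathfrak B+\mathfrak T+\mathfrak T^*.$$

### Step 4. Global testing controls $\mathfrak A$

For sets $E,E'$ attached to a scale $t$, let $A[E,E']\varphi=t^{-s}1_{E'}\int_E\varphi\,d\sigma$. Call a family of such operators *controlled* if its $\ell^2$-bound is $\lesssim\mathfrak G+\mathfrak G^*$. By positivity, control is preserved when the sets shrink and under unions of boundedly many sets.

By (K1) and $|k|\approx d^{-s}$, there is $C_1\ge10$ such that
$$|P_\sigma1_S(z)|\gtrsim d(z,S)^{-s}\sigma(S)\quad\text{if }\operatorname{diam}S\le2d(z,S)/C_1.\tag{8.3}$$
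Global testing, Stein's inequality and duality now give the following.

$(\ast)$ Let $J$ range over a dyadic grid, with $|J|\approx t$. If $C_1|J|\le d\lesssim t$ on $Q_J\times S$, then the families $A[Q_J,S]$ and $A[S,Q_J]$ are controlled.

Fix small constants $\eta_2\ll\eta_1\ll1/C_1$. Let $(E,E')$ be a Whitney pair of scale $t$, and let $I'$ be the base of $E'$. The part of $E'$ below height $\eta_1t$ is handled by $(\ast)$, after covering it by small boxes. Let $E''$ be the rest of $E'$.

Choose $L\supset100C_1I'$ from one of the three grids, with $|L|\approx t$. We take $\ell_0$ small enough that all these boxes remain small. Since $E\subset Q_L$, it suffices to control $A[Q_L,E'']$. Put
$$\Omega=\{w\in Q_L:\ v<\eta_2t\ \text{ or }\ |w-x_{I'}|>2C_1t\}.$$
By $(\ast)$, the family $A[\Omega,E'']$ is controlled. For the low part of $\Omega$ use small boxes, and for the distant part use $E''\subset Q_{I'}$.

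Cover $Q_L\setminus\Omega$ by boundedly many half-open squares $S$ of side $\eta_2t$, lying at height at least $\eta_2t$. By (8.3), $t^{-s}\sigma(S)\lesssim|P_\sigma1_S|$ on $E''$.

Each $1_S$ is a signed sum of the indicators of four half-strips $[x_0,\infty)\times[0,h)$, with $\eta_2t\le h\le3C_1t$. Each half-strip is a row of boxes of length $h$. Truncate each row as soon as it passes $x_{I'}+3C_1t$. This gives
$$1_S=\sum_j\pm1_{Q_j}+O(1_\Omega),$$
with boundedly many boxes $Q_j\subset Q_L$. Summing over the squares, we obtain on $E''$
$$t^{-s}\sigma(Q_L)\lesssim\sum_j|P_\sigma1_{Q_j}|+A[\Omega,E'']1_{Q_L}.$$
So the pairs $(Q_L,t^{-s}\sigma(Q_L)1_{E''})$ have quadratic constant $\lesssim\mathfrak G+\mathfrak G^*$. By Stein's inequality, $A[Q_L,E'']$ is controlled. Hence $\mathfrak A\lesssim\mathfrak G+\mathfrak G^*$, and (8.2) gives
$$N\lesssim\mathfrak G+\mathfrak G^*+\mathfrak m.\tag{8.4}$$

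### Step 5. Removing $\mathfrak m$

Assume $\mathfrak G+\mathfrak G^*<\infty$, so that $N<\infty$. For $n\ge1$ and irrational $h\in(0,1)$,
$$\int_0^1e^{-2\pi inx}1_{Q_{[x,x+h)}}(w)\,dx=c_{n,h}\,e^{-2\pi inu}1_{\{v<h\}},\qquad c_{n,h}\ne0.$$
Finite linear combinations of these functions approximate $(1-v)^ne^{-2\pi inu}$ uniformly. In disc coordinates this function is $\bar w^n$. So for every $\varepsilon>0$,
$$\|P_\sigma\bar w^n\|_{q,\omega}\le(C_{n,\varepsilon}\mathfrak G+\varepsilon N)\,\sigma(\mathbb D)^{1/p}.$$
The same holds for $n=0$, by testing on $Q_{\mathbb T}$.

Take $L^q(\omega)$ norms in the identity $\sigma(\mathbb D)=\sum_nc_nz^nP_\sigma\bar w^n(z)$. Use the last estimate for finitely many $n$, and the bound $N$ for the tail. This yields $\mathfrak m\le C_\varepsilon\mathfrak G+\varepsilon N$ for every $\varepsilon>0$. Absorbing the last term in (8.4) gives $N\lesssim\mathfrak G+\mathfrak G^*$. ∎

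## 9. Quadratic testing and cancellation are both needed

Let $s=2$ and $p=q$. Let $\sigma$ be normalized arc length on $|w|=\varrho$, with $\varrho$ close to $1$, and let $d\omega=(1-|z|)^{p-1}dA$. Direct integration gives
$$|P_\sigma1_{Q_I}(z)|\lesssim\sum_{e\in\partial I}|z-e|^{-1}\quad(I\ne\mathbb T),\qquad|P_\omega1_{Q_I}|\lesssim|I|^{p-1}.$$
Also $\sigma(Q_I)\in\{0,|I|\}$ and $\omega(Q_I)\approx|I|^{p+1}$. Hence the single-box versions of $\mathfrak B$, $\mathfrak T$ and $\mathfrak T^*$ are bounded uniformly in $\varrho$.

On the other hand, $P_\sigma f(z)=\sum_{n\ge0}(n+1)\hat f(n)\varrho^nz^n$. Take $p<2$ and $f=\sum_{j=1}^me^{2\pi i2^ju}$. Then $\|f\|_{p,\sigma}\le m^{1/2}$. Considering the annuli $1-|z|\approx2^{-j}$ shows that $\|P_\sigma f\|_{p,\omega}\gtrsim m^{1/p}$ once $\varrho$ is close enough to $1$. So the single-box constants do not control the norm for $p<2$. By duality they do not control it for $p>2$ either.

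For $p=2$, the norms of $P_\sigma$ stay bounded by Theorem A. But $P_\sigma^+1(z)\approx(1-\varrho|z|)^{-1}$, and its $L^2(\omega)$ norm tends to infinity as $\varrho\to1$. Thus the two-weight norms of $P$ and $P^+$ are not comparable.
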